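# Density estimation with unknown, signal-dependent measurement error

Claude

*Autonomous unpublished manuscript*

The distribution of a measurement error often changes, in an unknown way, with the quantity being measured. Three measurements per individual are known to identify the density of interest in this situation. We determine how accurately it can be estimated. For a density of Sobolev smoothness $\beta$ and conditionally centered errors that are ordinary smooth of order $\alpha>3/2$, the minimax rate is $n^{-2\beta/(2\beta+4\alpha+2)}$, for every fixed number $r\ge3$ of replicates. It is attained by an explicit estimator that uses no model for the error. With two replicates, consistent estimation is impossible. For supersmooth errors, the estimator attains the logarithmic rates of the problem with known errors. We also treat three different measuring devices, only one of which has to be unbiased.

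*Keywords:* conditional heteroscedasticity; deconvolution; minimax rates; nonclassical measurement error; replicated observations; Stieltjes transform

## 1. Introduction

We study the estimation of a density $f$ when the variable $X\sim f$ can only be observed with error. In the classical version of the problem, the errors are independent of $X$ and have one known distribution. If $f$ has smoothness $\beta$, the optimal rate for squared error is then $n^{-2\beta/(2\beta+2\alpha+1)}$ for ordinary smooth errors, whose characteristic function decays like $|t|^{-\alpha}$. It is $(\log n)^{-\beta}$ for normal errors; see Carroll and Hall (1988) and Fan (1991).

Much later work has aimed to remove the assumption of a single known error distribution. Delaigle and Meister (2008) found the optimal rates when each individual has a different known error density. They also indicated how replicates give consistency when these densities are unknown but symmetric. Unknown errors are treated by Li and Vuong (1998), Delaigle, Hall and Meister (2008), McIntyre and Stefanski (2011), Comte and Kappus (2015) and Capitao-Miniconi, Gassiat and Lehéricy (2024), among others. All of these authors keep the errors independent of $X$, so that characteristic functions factorize. Schennach (2004) needs this independence for one of two errors.

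In many applications, however, $X$ itself is the source of the heteroscedasticity. Dietary recall data are a standard example; see Staudenmayer, Ruppert and Buonaccorsi (2008) and Sarkar *et al.* (2014), who develop Bayesian methods for such errors. This leads to the model

$$Y_{j,l}=X_j+\varepsilon_{j,l},\qquad j=1,\dots,n,\quad l=1,\dots,r,\qquad \mathrm E(\varepsilon_{j,l}\mid X_j)=0. \tag{1.1}$$

The individuals are independent and $X_j\sim f$. Given $X_j=x$, the replicates $Y_{j,1},\dots,Y_{j,r}$ are independent with an unknown density $k(\cdot\mid x)$. Both the scale and the shape of the error may vary with $x$.

Hu and Schennach (2008) proved, by diagonalizing an integral operator, that three measurements identify models of this kind. They also proposed a sieve likelihood estimator. Guo *et al.* (2026) construct estimators of functionals, such as latent means, in related models. To our knowledge, neither an explicit rate in $L_2$ nor a minimax lower bound has been obtained for $f$ in model (1.1). We show that, for ordinary smooth errors of order $\alpha>3/2$ and any fixed $r\ge3$, the minimax rate is

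$$n^{-2\beta/(2\beta+4\alpha+2)} .$$

Thus, when the error law is unknown and may depend on $X$, the variance $(nh^{2\alpha+1})^{-1}$ of classical deconvolution at bandwidth $h$ becomes $(nh^{2(2\alpha+1)})^{-1}$.

For the upper bound, we replace the Fourier transform of $f$ by its Stieltjes transform, which turns out to be determined by a *linear* equation in observable quantities. For the lower bound, we construct isometries that change $f$ and $k$ together while preserving the law of every pair of replicates.

Section 2 gives the estimator and the main theorem. Section 3 deals with two replicates and with very smooth errors, and Section 4 with measurements that have different conditional laws. The proofs are collected in Section 5.

## 2. The estimator and its rates of convergence

### 2.1. Construction

Let $r\ge3$. Write $(W,Y,Z)$ for the first three replicates of an individual and $\mathrm E_n$ for the average over the $n$ individuals. Put $Kg(x)=\int g(y)k(y\mid x)\,dy$. Throughout, $M\ge1$ is fixed.

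**Condition A.** *For all $x$ in the support of $X$ and all $y$,*

$$\int y\,k(y\mid x)\,dy=x, \tag{A.1}$$

$$\int (y-x)^4k(y\mid x)\,dy\le M\quad\text{and}\quad k(y\mid x)\le M(1+|y-x|)^{-2}. \tag{A.2}$$

We estimate $f$ on a bounded interval, taken to be $[0,1]$. The support of $f$ is not restricted. Let $\Omega=\{x+ih:-1\le x\le2,\ 0<h\le1\}$. For $z=x+ih\in\Omega$, set

$$\psi_z(u)=\frac1{u-z},\qquad m(z)=\mathrm E\,\psi_z(X).$$

If we knew a function $g$ with $Kg=\psi_z$, that is, a deconvolution kernel, then $\mathrm E_n\,g(Y)$ would be unbiased for $m(z)$. By conditional independence and (A.1), such a function satisfies

$$\mathrm E\big[\{(W-z)g(Y)-1\}\,v(Z)\big]=0\qquad\text{for all test functions }v. \tag{2.1}$$

This equation involves only the law of the data. Conversely, if $g$ solves (2.1), taking for $v$ a deconvolution kernel gives $\mathrm E\,g(Y)=m(z)$. So a deconvolution kernel has to exist, but we do not have to know it.

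Equation (2.1) has the form of an instrumental regression (Newey and Powell (2003)), and $g$ plays the role of the bridge functions of Miao, Geng and Tchetgen Tchetgen (2018). We solve it in the Hilbert space $\mathcal H_z$ of locally absolutely continuous $g:\mathbb R\to\mathbb C$ that vanish at $\pm\infty$ and satisfy

$$\|g\|_z^2=h^2\int|g'(y)|^2(1+|y-x|/h)^{5/2}\,dy<\infty .$$

Integrating $g'$ from $y$ to infinity, away from $x$, and using the Cauchy–Schwarz inequality gives

$$|g(y)|^2\le\rho_z(y)\|g\|_z^2,\qquad \rho_z(y)=h^{-1}(1+|y-x|/h)^{-3/2}. \tag{2.2}$$

Let $(\cdot,\cdot)$ be the symmetric *bilinear* form with $(\bar g,g)=\|g\|_z^2$. Define $\hat\mu\in\mathcal H_z$ and operators $\hat A,\hat B$ on $\mathcal H_z$ by

$$(\hat\mu,g)=\mathrm E_n\,g(Y),\qquad (g,\hat Av)=\tfrac12\mathrm E_n\{g(Y)v(Z)+v(Y)g(Z)\},$$

$$(g,\hat Bv)=\tfrac12\mathrm E_n\big[(W-x)\{g(Y)v(Z)+v(Y)g(Z)\}\big].$$

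Both operators are real, self-adjoint and of rank at most $2n$. With $\hat A_+$ the positive part of $\hat A$, put

$$\hat m(z)=\Big(\hat\mu,\ \big\{\hat B-i(h\hat A_++n^{-1/2}I)\big\}^{-1}\hat\mu\Big). \tag{2.3}$$

This is a matrix computation in dimension at most $2n$, with no parameter to tune. Pairs of matrices analogous to $(\hat A,\hat B)$ are diagonalized in spectral methods for finite mixtures; see Bonhomme, Jochmans and Robin (2016).

Since $f(x)=\pi^{-1}\operatorname{Im}m(x+i0)$ almost everywhere, it remains to extrapolate to the real axis. Colbrook, Horning and Townsend (2021) use a related step to compute spectral measures from resolvents. We use the Taylor polynomial of $m$ at $x+ih_n$, written through Cauchy's formula. For a bandwidth $h_n\le1/2$, an integer $q\ge1$ and $x\in[0,1]$, our estimator is

$$\hat f(x)=\frac1{2\pi^2}\operatorname{Im}\int_0^{2\pi}\hat m\big(x+ih_n-\tfrac i2h_ne^{i\vartheta}\big)\sum_{l=0}^{q-1}2^le^{-il\vartheta}\,d\vartheta. \tag{2.4}$$

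### 2.2. Risk bounds and optimality

Our first result requires no invertibility of $K$ and no smoothness. It bounds the error of $\hat m(z)$ in terms of the best approximate deconvolution kernel, through

$$\Lambda_n(z)=\inf_{g\in\mathcal H_z}\Big\{h^{-1}\mathrm E|(X-z)Kg(X)-1|^2+n^{-1/2}\big(1+\|g\|_z^2\big)\Big\}.$$

**Theorem 2.1.** *Under Condition A, for every distribution of $X$ and every $z=x+ih\in\Omega$ with $nh^2\ge1$,*

$$\mathrm E|\hat m(z)-m(z)|^2\le c\,\Lambda_n(z)^2,$$

*where $c$ depends only on $M$.*

Write $f^{\rm ft}(t)=\int e^{itx}f(x)\,dx$. For $\beta>0$, let $\mathcal F_{\beta,C}$ be the class of densities with $\int|f^{\rm ft}(t)|^2(1+t^2)^\beta dt\le C$. The risk of an estimator $\hat f$ is

$$\mathrm{MISE}=\mathrm E\int_0^1(\hat f-f)^2 .$$

**Lemma 2.1.** *Let $f\in\mathcal F_{\beta,C}$ and $q\ge\beta$. For any estimator $\hat m$, the estimator (2.4) satisfies*

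$$\mathrm{MISE}\le C(eh_n/q)^{2\beta}+4^q\sup\big\{\mathrm E|\hat m(z)-m(z)|^2:\ z\in\Omega,\ \operatorname{Im}z\ge h_n/2\big\}.$$

In classical deconvolution, ordinary smoothness of order $\alpha$ means that deconvolution kernels at bandwidth $h$ have squared norm of order $h^{-2\alpha-1}$. This formulation still makes sense when $K$ is not a convolution.

**Condition B.** *For every $z=x+ih\in\Omega$, there is $g_z\in\mathcal H_z$ such that $Kg_z(X)=\psi_z(X)$ almost surely and $\|g_z\|_z^2\le Mh^{-2\alpha-1}$.*

The next result gives sufficient conditions in terms of $\phi(x,t)=\mathrm E(e^{it\varepsilon}\mid X=x)$.

**Proposition 2.1.** *Let $\alpha>1$. Condition B holds, for some $M$, in each of the following cases.*

(a) *The function $\phi$ does not depend on $x$, has no zeros, and satisfies $|(1/\phi)^{(l)}(t)|\le c(1+|t|)^{\alpha-l}$ for $l=0,1,2$.*

(b) *The variable $X$ takes values in a compact interval $J$. Uniformly in $x\in\mathbb R$, we have $|\partial_x^j\partial_t^l\phi(x,t)|\le c_{j,l}(1+|t|)^{-\alpha-l}$ for all $j,l$, and $|\phi(x,t)|\ge c|t|^{-\alpha}$ for large $|t|$. No nonzero smooth $u$ supported in $J$ satisfies $\int u(x)k(\cdot\mid x)\,dx=0$.*

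(c) *We have $\alpha=2$, $X$ is bounded, and $\varepsilon=\sigma(X)\xi$, where $\xi$ is Laplace and independent of $X$, and $\sigma$ is any positive $C^\infty$ function.*

The last requirement in (b) is the injectivity that one assumes even when $k$ is known. Let $\mathcal M_{\alpha,\beta}$ be the set of pairs $(f,k)$ such that $f\in\mathcal F_{\beta,C}$ and Conditions A and B hold. We can now state the main result.

**Theorem 2.2.** *Let $\alpha>3/2$, $\beta>0$ and $r\ge3$ be fixed.*

(a) *With $q=\lceil\beta\rceil$ and $h_n=\frac12n^{-1/(2\beta+4\alpha+2)}$, the estimator (2.3)–(2.4) satisfies*

$$\sup_{\mathcal M_{\alpha,\beta}}\mathrm{MISE}=O\big(n^{-2\beta/(2\beta+4\alpha+2)}\big).$$

(b) *If $C$ and $M$ are large enough, there is $c>0$ such that every estimator based on all $nr$ observations satisfies*

$$\sup_{\mathcal M_{\alpha,\beta}}\mathrm{MISE}\ge c\,n^{-2\beta/(2\beta+4\alpha+2)}.$$

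If the functions $g_z$ were known, Lemma 2.1 applied to $\mathrm E_n\,g_z(Y)$ would give the classical rate $n^{-2\beta/(2\beta+2\alpha+1)}$. For unknown symmetric errors independent of $X$, the classical rate remains attainable when $f$ is smooth enough (Delaigle, Hall and Meister (2008)). In model (1.1), by contrast, there is a polynomial loss for every $\beta$, and no fixed number of further replicates reduces its order.

Part (a) holds, with the same proof, for every $\alpha>0$. We do not claim that it is sharp for $\alpha\le3/2$. The alternatives used in (b) change the shape of the error with $x$, so faster rates may be possible in a submodel where only the scale changes. We do not study data-driven choices of $h_n$.

## 3. Some limiting cases

We now examine two boundaries of Theorem 2.2: too few replicates, and errors too smooth for Condition B.

### 3.1. Two replicates

When the errors are independent of $X$, two replicates suffice under the conditions of Li and Vuong (1998). The construction behind Theorem 2.2(b) shows that this fails in model (1.1).

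**Theorem 3.1.** *Let $r=2$, $\alpha>3/2$ and $\beta>0$, and let $C$ and $M$ be large enough. There are two pairs in $\mathcal M_{\alpha,\beta}$ that give the same law to the data and whose densities $f$ differ on $[0,1]$. In one pair, the errors are independent of $X$. In both, the conditional error variance is constant.*

Thus an analysis of duplicate measurements that assumes independent errors can be inconsistent in a way that no test on those data can reveal.

### 3.2. Very smooth errors

For errors such as the normal, we use approximate solutions of $Kg=\psi_z$ in Theorem 2.1. Let $\gamma\ge1$.

**Condition C.** *For every $z\in\Omega$ with $\operatorname{Im}z\ge1/4$ and every $\omega\ge1$, there is $g\in\mathcal H_z$ such that*

$$\mathrm E|(X-z)Kg(X)-1|^2\le Me^{-\omega/M}\quad\text{and}\quad\|g\|_z^2\le\exp(M\omega^\gamma).$$

**Theorem 3.2.** *Let $r\ge3$.*

(a) *With $h_n=1/2$ and $q=\lfloor(2M)^{-1}\{(\log n)/(4M)\}^{1/\gamma}\rfloor$, the estimator (2.3)–(2.4) has $\mathrm{MISE}=O\{(\log n)^{-2\beta/\gamma}\}$, uniformly over $f\in\mathcal F_{\beta,C}$ and $k$ satisfying Conditions A and C.*

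(b) *Condition C holds with $\gamma=2$ and $M$ large enough for standard normal errors and every $f$. It also holds when $X$ is bounded and the errors are conditionally $N(0,\sigma_0^2+\sigma_1^2X^2)$, with $\sigma_0,\sigma_1>0$.*

(c) *For $\gamma=2$ and $C,M$ large enough, the rate in (a) is minimax optimal.*

For consistency alone, no quantitative assumption on the inverse of $K$ is needed. Call $k$ *complete* if $\mathrm E|u(X)|<\infty$ and $\mathrm E\{u(X)\mid Y\}=0$ imply $u(X)=0$ almost surely.

**Theorem 3.3.** *Let $r\ge3$. There is an estimator, depending only on $\beta$ and $C$, whose MISE tends to zero whenever $f\in\mathcal F_{\beta,C}$, $\mathrm EX^2<\infty$, Condition A holds and $k$ is complete.*

## 4. The case of three different measuring devices

As in Hu and Schennach (2008), the measurements need not be replicates. Suppose that we observe $n$ independent copies of $(W,Y,Z)$, whose components are conditionally independent given $X$ and have three unknown conditional laws.

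**Condition D.**

(D.1) *We have $\mathrm E(W\mid X)=X$ and $\mathrm E(e^{|W|/M}\mid X)\le M$. The conditional densities of $Y$ and $Z$ are bounded by $M$.*

(D.2) *For every $z=x+ih\in\Omega$, there are centers $\tau_1,\tau_2\in[-M,M]$ and functions $g_z\in\mathcal H_{\tau_1+ih}$ and $v_z\in\mathcal H_{\tau_2+ih}$ such that*

$$\mathrm E\{g_z(Y)\mid X\}=\mathrm E\{v_z(Z)\mid X\}=\psi_z(X),$$

$$\|g_z\|^2_{\tau_1+ih}\le Mh^{-2\alpha_1-1},\qquad\|v_z\|^2_{\tau_2+ih}\le Mh^{-2\alpha_2-1}.$$

Only $W$ has to be unbiased, and its error may be arbitrarily smooth. Note that (D.1) makes $X$ bounded. Because the centers are unknown, Condition D is preserved, up to the value of $M$, when $Y$ and $Z$ undergo unknown bi-Lipschitz transformations. It therefore covers miscalibrated devices. It also covers skewed errors such as centered gamma errors, which are shifts of errors in Proposition 2.1(a).

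**Theorem 4.1.** *Let $\alpha_1,\alpha_2>3/2$, $\beta>0$ and $\nu=2\beta/(2\beta+2\alpha_1+2\alpha_2+2)$. For $C$, $M$ and $n$ large enough, the minimax MISE over $f\in\mathcal F_{\beta,C}$ and all laws satisfying Condition D lies between $c_1n^{-\nu}$ and $c_2(n/\log n)^{-\nu}$, where $c_1,c_2>0$. Over the subclass in which $\tau_1=\tau_2=x$, it is of exact order $n^{-\nu}$.*

## 5. Proofs

The letter $c$ denotes positive constants that may change from line to line. They never depend on $n$, on $z$, or on the quantities $\omega,a,N,\theta$ introduced below. We write $H^s$ for the $L_2$-Sobolev spaces.

**Proof of Theorem 2.1.** Write $\|\cdot\|=\|\cdot\|_z$, $\rho=\rho_z$ and $\lambda=n^{-1/2}$.

*Step 1: moments.* For $l=1,2$,

$$\mathrm E\{\rho(Y)^l\mid X\}\le c\,h^{1-l}(1+|X-x|)^{-l}. \tag{5.1}$$

Indeed, $\int\rho^l\le4h^{1-l}$ and $k\le M$, which settles the case $|X-x|\le1$. Otherwise, use $k(y\mid X)\le4M|X-x|^{-2}$ where $|y-x|\le|X-x|/2$, and $\rho(y)\le c|X-x|^{-3/2}$ elsewhere.

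Let $\mu,A,B$ be the expectations of $\hat\mu,\hat A,\hat B$, and put

$$\Delta=\|\hat\mu-\mu\|+\|\hat A-A\|_{\rm HS}+\|\hat B-B\|_{\rm HS},\qquad\kappa=1+\Delta/\lambda,$$

where HS denotes the Hilbert–Schmidt norm. By (2.2), the summands of these three averages have norm at most

$$\zeta=\rho(Y)^{1/2}+(1+|W-x|)\rho(Y)^{1/2}\rho(Z)^{1/2}.$$

Conditional independence, (A.2) and (5.1) give $\mathrm E\zeta^2\le c$ and $\mathrm E\zeta^4\le ch^{-2}$. For centered i.i.d. vectors in a Hilbert space, expanding the fourth power gives

$$\mathrm E\Big\|\sum_{j=1}^n\xi_j\Big\|^4\le n\,\mathrm E\|\xi_1\|^4+3n^2(\mathrm E\|\xi_1\|^2)^2 .$$

Since $nh^2\ge1$, we conclude that $\mathrm E\kappa^4\le c$.

*Step 2: an identity.* Put $T=B-ihA$, $\Sigma=h\hat A_++\lambda I$ and $\hat T=\hat B-i\Sigma$. By conditional independence and (A.1),

$$(g,Av)=\mathrm E\{Kg(X)Kv(X)\},\qquad(g,Tv)=\mathrm E\{(X-z)Kg(X)Kv(X)\}.$$

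In particular, $A\ge0$. The operator $\hat A_+$ is the Hilbert–Schmidt projection of $\hat A$ on the cone of non-negative operators, so $\|\hat A_+-A\|_{\rm HS}\le\|\hat A-A\|_{\rm HS}$. Consequently,

$$\|\hat T-T\|\le\kappa\lambda\qquad\text{and}\qquad hA\le\kappa\Sigma. \tag{5.2}$$

We can write $\hat T=\Sigma^{1/2}(S-iI)\Sigma^{1/2}$ with $S$ self-adjoint, and $\|(S-iI)^{-1}\|\le1$. Hence $\hat T$ is invertible and

$$|(w,\hat T^{-1}w)|\le\|\Sigma^{-1/2}w\|^2\qquad\text{for all }w\in\mathcal H_z. \tag{5.3}$$

Fix $g\in\mathcal H_z$ such that $\eta=(X-z)Kg(X)-1$ is square integrable, and let $w=\hat\mu-\hat Tg$. Since $\hat T$ is symmetric for the bilinear form,

$$\hat m(z)=2(\hat\mu,g)-(g,\hat Tg)+(w,\hat T^{-1}w).$$

Expanding $\eta^2$ gives

$$m(z)=2(\mu,g)-(g,Tg)+\mathrm E\{\eta^2/(X-z)\}.$$

Subtracting, and using (5.2), (5.3) and $|X-z|\ge h$, we obtain

$$|\hat m(z)-m(z)|\le h^{-1}\mathrm E|\eta|^2+\kappa\lambda(1+\|g\|)^2+\|\Sigma^{-1/2}w\|^2 .$$

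*Step 3: the quadratic term.* Split $w=w_1+w_2$ with $w_1=\mu-Tg$. Then $\|w_2\|\le\kappa\lambda(1+\|g\|)$, so

$$\|\Sigma^{-1/2}w_2\|^2\le\kappa^2\lambda(1+\|g\|)^2 .$$

For every $v$, we have $(w_1,v)=-\mathrm E\{\eta\,Kv(X)\}$. By (5.2),

$$|(w_1,v)|^2\le\mathrm E|\eta|^2\,(\bar v,Av)\le\kappa h^{-1}\mathrm E|\eta|^2\,\|\Sigma^{1/2}v\|^2 .$$

It follows that $\|\Sigma^{-1/2}w_1\|^2\le\kappa h^{-1}\mathrm E|\eta|^2$. Altogether,

$$|\hat m(z)-m(z)|\le3\kappa^2\big\{h^{-1}\mathrm E|\eta|^2+\lambda(1+\|g\|)^2\big\}.$$

Only $\kappa$ is random on the right-hand side. Square, take expectations and minimize over $g$. $\square$

**Proof of Lemma 2.1.** Let $\tilde f$ be (2.4) with $m$ in place of $\hat m$, defined for all real $x$. By Cauchy's formula,

$$\tilde f(x)=\pi^{-1}\operatorname{Im}\sum_{l<q}m^{(l)}(x+ih_n)(-ih_n)^l/l! .$$

Since $m(z)=i\int_0^\infty e^{itz}f^{\rm ft}(-t)\,dt$, it follows that

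$$\tilde f^{\rm ft}(t)=P_q(h_n|t|)f^{\rm ft}(t),\qquad P_q(u)=e^{-u}\sum_{l<q}u^l/l! .$$

For $q\ge\beta$, we have $0\le1-P_q(u)\le\min(1,u^q/q!)\le(eu/q)^\beta$. Parseval's identity gives $\|\tilde f-f\|_2^2\le(2\pi)^{-1}C(eh_n/q)^{2\beta}$.

The sum in (2.4) has modulus at most $2^q$. Hence, for $x\in[0,1]$, $\mathrm E|\hat f(x)-\tilde f(x)|^2$ is at most $\pi^{-2}4^q$ times the supremum in the statement. The two bounds together prove the lemma. $\square$

To verify Condition B, we need an auxiliary result. Let $p(D)$ be the Fourier multiplier that sends $e^{ity}$ to $p(t)e^{ity}$. From now on, $d=\lceil\alpha\rceil+1$.

**Lemma 5.1.** *Let $\alpha>1$ and $z=x+ih\in\Omega$. Suppose that $|p^{(l)}(t)|\le(1+|t|)^{\alpha-l}$ for $l=0,1,2$. The following hold with $c$ depending only on $\alpha$.*

(a) *If $|F^{(l)}(u)|\le h^{-l}|u-z|^{-2}$ for $0\le l\le d$, then $|p(D)F(y)|\le ch^{-\alpha}|y-z|^{-2}$.*

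(b) *If $|G^{(l)}(u)|\le|u-z|^{-l-1}$ for $0\le l\le d+1$, then $p(D)G\in\mathcal H_z$ and $\|p(D)G\|_z^2\le ch^{-2\alpha-1}$.*

**Proof.** Take a smooth dyadic partition of unity $1=\sum_{j\ge0}\chi_j(t)$, with $\chi_0$ supported in $|t|\le2$ and $\chi_j$ in $2^{j-1}\le|t|\le2^{j+1}$ for $j\ge1$. Let $C_b(u)=b/\{\pi(u^2+b^2)\}$ be the Cauchy density.

For $l=0$, and also for $l=d$ when $j\ge1$, the function $(p\chi_j)(D)F$ is obtained by applying the multiplier $p(t)\chi_j(t)(it)^{-l}$ to $F^{(l)}$. A direct bound and two integrations by parts show that the convolution kernel of this multiplier is at most $c\,2^{j(\alpha-l)}C_{2^{-j}}$ in modulus. Now $|u-z|^{-2}=(\pi/h)C_h(u-x)$ and $C_b*C_h=C_{b+h}$. Therefore

$$|(p\chi_j)(D)F(y)|\le c\,2^{j(\alpha-l)}h^{-l}(1+2^{-j}/h)\,|y-z|^{-2}.$$

Use $l=0$ when $2^j\le1/h$ and $l=d$ otherwise. Since $1<\alpha<d$, both geometric sums are $O(h^{-\alpha})$. This proves (a).

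In (b), $G\in H^{d+1}$, so $p(D)G$ belongs to $H^1$ and vanishes at infinity. Apply (a) to $F=G'$, and note that

$$h^2\int h^{-2\alpha}|y-z|^{-4}(1+|y-x|/h)^{5/2}\,dy\le ch^{-2\alpha-1}. \tag{5.4}$$

This proves (b). $\square$

**Proof of Proposition 2.1.** (a) Apply Lemma 5.1(b) to constant multiples of $p=1/\phi$ and $G=\psi_z$.

(b) Here $K=\phi(x,D)$ is an elliptic pseudodifferential operator of order $-\alpha$. We use three standard facts (Hörmander (1985), Section 18.1), calling an operator smoothing if it is bounded from every $H^s$ to every $H^{s'}$.

- There is an operator $P=p(y,D)$ of order $\alpha$ such that $KP-I$ is smoothing.
- An operator of order $\alpha$ is bounded from $H^{s+\alpha}$ to $H^s$.
- Multiplying $K$ on its two sides by smooth cut-offs with separated supports gives a smoothing operator.

Take $\chi\in C_c^\infty$ equal to one near $J$, and put $SG=\chi P(\chi G)$. These facts give a smoothing operator $R$ such that

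$$KSG=G+R(\chi G)\quad\text{on }J. \tag{5.5}$$

With $F=\chi\psi_z$,

$$(S\psi_z)'=\chi'PF+\chi\,(\partial_yp)(y,D)F+\chi PF'.$$

Since $|u-z|$ is bounded on the support of $\chi$, both $F$ and $F'$ satisfy the hypothesis of Lemma 5.1(a) up to a constant. Applying that lemma for each fixed $y$, and then (5.4), gives $\|S\psi_z\|_z^2\le ch^{-2\alpha-1}$.

It remains to remove $w_z=R(\chi\psi_z)$. As $\psi_z$ is the derivative of $\log(\cdot-z)$, the functions $\chi\psi_z$ are bounded in $H^{-1}$, uniformly over $\Omega$. Hence the $w_z$ are bounded in $H^d(J)$.

Let $\mathcal E:H^d(J)\to H^d(\mathbb R)$ be an extension operator. By (5.5), $KS\mathcal E$ is a compact perturbation of the identity on $H^d(J)$. Its range is therefore closed and of finite codimension.

Moreover, $K(C_c^\infty)$ is dense in $H^d(J)$. To see this, let $u$ be a continuous functional that annihilates it, viewed as a distribution supported in $J$. Then $\langle u,G\rangle=\langle u,(I-KP)G\rangle$ for every Schwartz function $G$, so $u$ is smooth. Also $\int u(x)k(\cdot\mid x)\,dx=0$, and so $u=0$ by assumption.

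Adding the images of finitely many functions in $C_c^\infty$ to the range of $KS\mathcal E$ thus yields all of $H^d(J)$. By the open mapping theorem, the equations $K\tilde g_z=w_z$ on $J$ have solutions that are bounded in $H^1$ and supported in a fixed compact set. For these, $\|\tilde g_z\|_z^2\le ch^{-1/2}$. Take $g_z=S\psi_z-\tilde g_z$.

(c) Let the compact interval $J$ contain the support of $X$. We may assume that $\sigma$ is constant outside a compact set. Then $\phi(x,t)=\{1+\sigma(x)^2t^2\}^{-1}$ satisfies the bounds in (b). Suppose that $u$ is smooth and supported in $J$, and that

$$\int u(x)\sigma(x)^{-1}e^{-|y-x|/\sigma(x)}dx=0\quad\text{for all }y.$$

The entire function $y\mapsto\int u(x)\sigma(x)^{-1}e^{(y-x)/\sigma(x)}dx$ vanishes to the left of $J$, and hence everywhere. Subtracting the two identities and differentiating twice gives

$$\frac{u(y)}{\sigma(y)^2}+\int_{-\infty}^y\frac{u(x)}{\sigma(x)^3}\sinh\frac{y-x}{\sigma(x)}\,dx=0 .$$

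Gronwall's inequality shows that $u=0$, so (b) applies. $\square$

**Proof of Theorem 2.2.** Condition B gives $\Lambda_n(z)\le cn^{-1/2}h^{-2\alpha-1}$. By Theorem 2.1 and Lemma 2.1,

$$\mathrm{MISE}\le c\big(h_n^{2\beta}+n^{-1}h_n^{-4\alpha-2}\big)$$

for large $n$. This proves (a). The proof of (b) has five steps.

*Step 1: an isometry that fixes polynomials.* Let $Q=rd$, and let $\mathcal P$ be the space of polynomials of degree at most $Q$. Choose a nonzero real $\varphi\in C_c^\infty(0,1)$ with $|\varphi|\le1$ that is orthogonal to all polynomials of degree at most $2Q$. A multiple of the derivative of order $2Q+1$ of a bump function will do. For $0\le a\le1/2$, put

$$s=(1+a\varphi)^{1/2},\qquad w_a=\varphi/(1+s).$$

Let $\Pi_a$ be the orthogonal projection of $L_2[0,1]$ on $w_a\mathcal P$, and define

$$U=s^{-1}(I-2\Pi_a)(I-2\Pi_0).$$

This operator has three properties.

(U1) $\int_0^1s^2\,(UG)(UH)=\int_0^1GH$ for all $G,H\in L_2[0,1]$.

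(U2) $Up=p$ for all $p\in\mathcal P$.

(U3) Each of $U-I$ and $U^{-1}-I$ is the sum of a multiplication operator and an integral operator. The multiplier and the kernel are smooth and are supported in $\operatorname{supp}\varphi$ and $(\operatorname{supp}\varphi)^2$, respectively. They and each of their derivatives are $O(a)$.

Property (U1) holds because reflections are isometries.

For (U2), note first that $\Pi_0p=0$, by the choice of $\varphi$. Next, $(s-1)p=aw_ap$ lies in $w_a\mathcal P$. The function $(s+1)p$ is orthogonal to $w_a\mathcal P$, because $(s+1)w_a=\varphi$. Hence $I-2\Pi_a$ sends $p=\frac12\{(s+1)p-(s-1)p\}$ to $sp$.

For (U3), the Gram matrix of the functions $w_a(u)u^l$, $0\le l\le Q$, is invertible and smooth in $a$. The kernel of $\Pi_a$ is therefore jointly smooth in $a$ and its two arguments, with the stated support. The same holds for the multipliers and kernels of $U^{\pm1}-I$, and these vanish at $a=0$.

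*Step 2: the hypotheses.* Let $k_0$ be the symmetric density with $k_0^{\rm ft}(t)=(1+t^2)^{-\alpha/2}$. It is a constant multiple of $|y|^{(\alpha-1)/2}$ times the modified Bessel function of the second kind of order $(\alpha-1)/2$, evaluated at $|y|$. The standard asymptotics of these functions give

$$k_0(y)\asymp(1+|y|)^{\alpha/2-1}e^{-|y|}\ \text{ on }\mathbb R,\qquad|k_0^{(l)}(y)|\le c_lk_0(y)\ \text{ for }|y|\ge1. \tag{5.6}$$

Let $f_0$ be a smooth, compactly supported density equal to $1/2$ on $[0,1]$. Divide $[0,1]$ into $N$ cells $I_1,\dots,I_N$ of length $\delta=1/N$. Set $a=a_0\delta^\beta$, where $a_0>0$ is a small constant.

For $\theta\in\{0,1\}^N$, let $U_\theta$ act on functions on $\mathbb R$ as follows. On each cell with $\theta_j=1$, it acts as $U$, transported to $I_j$ by the increasing affine map. Elsewhere it is the identity. Define

$$f_\theta(x)=f_0(x)\Big\{1+a\sum_{j=1}^N\theta_j\varphi(Nx-j+1)\Big\},\qquad k_\theta(y\mid x)=U_\theta\{k_0(y-\cdot)\}(x).$$

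Each $f_\theta$ is a density. We have $\|f_\theta-f_0\|_{H^l}\le c_la\delta^{-l}$ for integers $l\ge0$, and hence for $l=\beta$ by interpolation. So $f_\theta\in\mathcal F_{\beta,C}$ for $C$ large enough.

By (U3) and (5.6), $|k_\theta(y\mid x)-k_0(y-x)|\le ca\,k_0(y-x)$. For small $a_0$, therefore,

$$\tfrac12k_0(y-x)\le k_\theta(y\mid x)\le\tfrac32k_0(y-x). \tag{5.7}$$

By Fubini's theorem, the operator associated with $k_\theta$ is $K_\theta g=U_\theta(k_0*g)$ for $g$ of polynomial growth. Convolution with $k_0$ preserves $\mathcal P$. By (U2), $k_\theta(\cdot\mid x)$ thus has the same moments of orders $0,\dots,Q$ as $k_0(\cdot-x)$. Together with (5.7), this shows that it is a probability density and that Condition A holds.

*Step 3: Condition B.* We claim that $G=U_\theta^{-1}\psi_z$ satisfies

$$|G^{(l)}(u)|\le c|u-z|^{-l-1},\qquad 0\le l\le d+1. \tag{5.8}$$

By (U3), $G-\psi_z$ is smooth and vanishes near the ends of the cells and outside $[0,1]$. The bound (5.8) is invariant under the rescaling of a cell. It is therefore enough to show that

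$$\big|\{(U^{-1}-I)\psi_\zeta\}^{(l)}(u)\big|\le c|u-\zeta|^{-l-1}\qquad\text{for }u\in[0,1],\ \operatorname{Im}\zeta>0 .$$

Suppose first that $|\zeta|\ge2$. By (U2), we may subtract from $\psi_\zeta$ its Taylor polynomial of degree $Q$ at zero. The remainder and its first $Q+1$ derivatives are $O(|\zeta|^{-Q-2})$ on $[0,1]$, and (U3) gives the bound.

Suppose next that $|\zeta|<2$, so that $|u-\zeta|\le3$. Leibniz's rule handles the multiplication operator. If $V(u,v)$ is the kernel of the integral operator, then

$$\int\partial_u^lV(u,v)\psi_\zeta(v)\,dv=-\int\partial_v\partial_u^lV(u,v)\log(v-\zeta)\,dv,$$

which is bounded uniformly in $u$ and $\zeta$. This proves (5.8).

Now let $g_z=p(D)G$ with $p(t)=(1+t^2)^{\alpha/2}$. Then $K_\theta g_z=U_\theta G=\psi_z$, and Lemma 5.1(b) gives $\|g_z\|_z^2\le ch^{-2\alpha-1}$. Hence all the pairs $(f_\theta,k_\theta)$ belong to $\mathcal M_{\alpha,\beta}$, for values of $C$ and $M$ that do not depend on $N$.

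*Step 4: the distance between neighbors.* Let $p_\theta$ be the joint density of the $r$ replicates of one individual. By (5.6) and (5.7),

$$p_\theta(y_1,\dots,y_r)\ge c\prod_{l=1}^rk_0(y_l). \tag{5.9}$$

Let $\theta$ and $\theta'$ differ only in that $\theta_j=1$ and $\theta_j'=0$. Write $G_l$ for the function $k_0(y_l-\cdot)$ on $I_j$, transported to $[0,1]$. Then

$$p_\theta-p_{\theta'}=\frac\delta2\,\Phi(G_1,\dots,G_r),\qquad\Phi(G_1,\dots,G_r)=\int_0^1\Big(s^2\prod_{l=1}^rUG_l-\prod_{l=1}^rG_l\Big).$$

The form $\Phi$ is multilinear, and (U3) gives $|\Phi|\le ca\prod_l\|G_l\|_\infty$ for arbitrary bounded arguments. It vanishes in two situations.

(i) *At most two arguments are non-constant.* The constants factor out, since $U1=1$, and (U1) applies.

(ii) *All arguments but one are polynomials of degree less than $d$.* Their product $p$ lies in $\mathcal P$. If $G$ is the remaining argument, then (U2) and (U1) give $\int s^2p\,UG=\int s^2(Up)(UG)=\int pG$.

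Let $e_l(y)$ be the uniform distance on $I_j$ between $k_0(y-\cdot)$ and the polynomials of degree less than $l$. Then $e_d(y)\le e_1(y)\le ck_0(y)$. Write each $G_l$ as the sum of three parts:

- a constant of size at most $ck_0(y_l)$;
- a polynomial of degree less than $d$ and of size at most $2e_1(y_l)$;
- a remainder of size $e_d(y_l)$.

Expand $\Phi$ accordingly. By (ii), every nonzero term contains at least two remainders. By (i), it also contains a third non-constant argument. Therefore

$$|p_\theta-p_{\theta'}|\le ca\delta\sum_{l_1,l_2,l_3\ \rm distinct}e_d(y_{l_1})\,e_d(y_{l_2})\,e_1(y_{l_3})\prod_{l\ne l_1,l_2,l_3}k_0(y_l). \tag{5.10}$$

We next show that

$$\int e_1^2/k_0\le c\delta^2,\qquad\int e_d^2/k_0\le c\delta^{2\alpha-1}. \tag{5.11}$$

For $|y|\ge2$, Taylor's formula and (5.6) give $e_l(y)\le c\delta^lk_0(y)$, which suffices on that range. For $|y|<2$, the weight $1/k_0$ is bounded.

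If $F\in H^l$, Taylor's formula and the Cauchy–Schwarz inequality bound the squared uniform distance on $I_j$ between $F(y-\cdot)$ and the polynomials of degree less than $l$ by

$$\delta^{2l-1}\int_{I_j}|F^{(l)}(y-x)|^2dx .$$

The integral of this bound over $y$ is $\delta^{2l}\|F^{(l)}\|_2^2$. Since $\alpha>3/2$, we have $k_0\in H^1$, and the first inequality in (5.11) follows.

For the second, split $k_0$ into its parts with frequencies $|t|\le1/\delta$ and $|t|>1/\delta$. Use $l=d$ for the former and $l=1$ for the latter. This gives a constant times

$$\delta^{2d}\int_{|t|\le1/\delta}|t|^{2d-2\alpha}dt+\delta^2\int_{|t|>1/\delta}|t|^{2-2\alpha}dt\le c\delta^{2\alpha-1}.$$

Combining (5.9), (5.10) and (5.11), we obtain, for either order of the two densities,

$$\chi^2(p_\theta,p_{\theta'})\le ca^2\delta^2\cdot\delta^{2(2\alpha-1)}\cdot\delta^2\le c\,\delta^{2\beta+4\alpha+2}. \tag{5.12}$$

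*Step 5: conclusion.* Take $N=\lceil n^{1/(2\beta+4\alpha+2)}\rceil$. The $\chi^2$-distance between the laws of the whole sample under neighboring hypotheses is then at most $(1+c/n)^n-1$, which is bounded.

By Assouad's lemma (Tsybakov (2009), Theorem 2.12), a uniform bound on these distances forces every estimator of $\theta$ to have maximal expected Hamming loss at least $cN$. On each cell, the two possible densities are at squared $L_2$-distance $ca^2\delta$. Choosing on each cell the one closer to a given estimator of $f$, we see that its maximal MISE is at least

$$cNa^2\delta\ge c\,n^{-2\beta/(2\beta+4\alpha+2)}.\qquad\square$$

**Proof of Theorem 3.1.** Carry out Steps 1–3 above with $r=2$ and $N=1$. The two densities $f_\theta$ differ on $[0,1]$. For $\theta=0$, the errors are independent of $X$, and the conditional variances agree under the two hypotheses. By (U1), the form $\Phi$ vanishes identically when $r=2$. The two laws of the data therefore coincide. $\square$

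**Proof of Theorem 3.2.** (a) Let $\omega=\{(\log n)/(4M)\}^{1/\gamma}$, which exceeds one for large $n$. Then

$$n^{-1/2}\exp(M\omega^\gamma)=\exp(-M\omega^\gamma)\le e^{-\omega/M}.$$

Hence $\Lambda_n(z)\le ce^{-\omega/M}$ for $\operatorname{Im}z\ge1/4$. Since $4^q\le e^{\omega/M}$, Theorem 2.1 and Lemma 2.1 give $\mathrm{MISE}\le c(\omega^{-2\beta}+e^{-\omega/M})$.

(b) Let $\chi$ be smooth, with values in $[0,1]$, equal to one on $[-1,1]$ and zero outside $[-2,2]$. For standard normal errors, take

$$g(y)=i\int_0^\infty e^{-it(y-z)}\chi(t/\omega)e^{t^2/2}\,dt .$$

Then $Kg$ is the same integral without the factor $e^{t^2/2}$. One integration by parts gives $|(u-z)Kg(u)-1|\le ce^{-\omega/4}$, and two give $|g'(y)|\le e^{c\omega^2}|y-z|^{-2}$. This is Condition C.

In the second example, choose $R$ with $|u-z|^2\le R$ for $u$ in the support of $X$ and $z\in\Omega$. The polynomial

$$p(u)=R^{-1}(u-\bar z)\sum_{0\le j<\omega}(1-|u-z|^2/R)^j$$

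has degree at most $3\omega$ and coefficients bounded by $e^{c\omega}$. On the support of $X$, it satisfies $|(u-z)p(u)-1|\le e^{-\omega/(16R)}$.

The operator $K$ sends $y^l$ to

$$\sum_j\binom l{2j}(2j-1)!!\,u^{l-2j}(\sigma_0^2+\sigma_1^2u^2)^j=\sum_jc_{l,j}u^{l-2j},$$

where $c_{l,0}\ge1$ and $0\le c_{l,j}\le(l\sigma_0^2/\sigma_1^2)^jc_{l,0}$. Back substitution in this triangular system gives a polynomial $\tilde p$ of the same degree as $p$, with $K\tilde p=p$ and coefficients bounded by $(2\omega)^{c\omega}$.

Take $g(y)=\tilde p(y)\chi(y/\omega)$. Then $\|g\|_z\le(2\omega)^{c\omega}$. The Cauchy–Schwarz inequality and the normal tail bound give

$$|Kg(X)-p(X)|\le(2\omega)^{c\omega}e^{-\omega^2/c}=O(e^{-\omega}).$$

So Condition C holds here too.

(c) It is enough to consider standard normal errors, for which the argument is classical. We use the building blocks of Delaigle and Meister (2008). Let

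$$f_\pm(x)=\frac1{2\pi(1+x^2)}+\frac{1-\cos x}{2\pi x^2}\,(1\pm\omega^{-\beta}\cos\omega x).$$

For large $\omega$, these are densities in $\mathcal F_{\beta,C}$ with $\int_0^1(f_+-f_-)^2\ge c\omega^{-2\beta}$.

The average of the $r$ replicates is sufficient, and under either hypothesis its density is at least $c/(1+y^2)$. The Fourier transform of $f_+-f_-$ is supported in $\{||t|-\omega|\le1\}$ and is bounded together with its derivative. By Parseval's identity, the $\chi^2$-distance for one individual is at most $c\omega^2\exp\{-(\omega-1)^2/r\}$. This is $o(1/n)$ for $\omega=2(r\log n)^{1/2}$. The two-point method gives the lower bound $c(\log n)^{-\beta}$. $\square$

**Proof of Theorem 3.3.** Fix $z\in\Omega$. Suppose that $v$ is orthogonal to $K(C_c^\infty)$ in $L_2\{|x-z|^2f(x)\,dx\}$. Then $u(x)=\bar v(x)|x-z|^2$ satisfies $\mathrm E|u(X)|<\infty$ and $\mathrm E\{u(X)\mid Y\}=0$, so $v=0$ by completeness. Thus $\psi_z$ lies in the closure of $K(C_c^\infty)$, and $\Lambda_n(z)\to0$. By Theorem 2.1, $\hat m(z)\to m(z)$ in probability.

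Let $z_l=1/l+i/2$ for $l\ge1$, and write $m_F$ for the Stieltjes transform of $F$. Choose $\check f$ in a countable $L_2$-dense subset of $\mathcal F_{\beta,C}$ so as to minimize, to within $1/n$,

$$\sum_{l\ge1}2^{-l}\min\{1,|m_{\check f}(z_l)-\hat m(z_l)|\}.$$

By the triangle inequality, the same sum with $m$ in place of $\hat m$ tends to zero in probability.

Now let $F_j\in\mathcal F_{\beta,C}$ satisfy $m_{F_j}(z_l)\to m(z_l)$ for all $l$. Since $\psi_z\in L_2$, the Stieltjes transform of any weak limit point of $(F_j)$ in $H^\beta$ agrees with $m$ at the points $z_l$. By analyticity, it agrees with $m$ on the upper half-plane, so the limit point is $f$. By Rellich's theorem, $F_j\to f$ in $L_2[0,1]$.

Hence $\int_0^1(\check f-f)^2\to0$ in probability. This loss is bounded, so its expectation also tends to zero. $\square$

**Proof of Theorem 4.1.** For the upper bound, we solve (2.1) by a min–max criterion, of the kind used for bridge functions by Kallus, Mao and Uehara (2021).

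Fix $z=x+ih\in\Omega$ with $nh^2\ge\log n$. For $l=1,2$, let $\mathcal G_l$ be the union, over $\tau\in h\mathbb Z\cap[-M-1,M+1]$, of the balls

$$\{g:\|g\|_{\tau+ih}^2\le6Mh^{-2\alpha_l-1}\}.$$

Moving a center by at most $h$ multiplies the squared norm by at most $2^{5/2}<6$. So $g_z\in\mathcal G_1$ and $v_z\in\mathcal G_2$.

Let $L(g,v)$ be the left-hand side of (2.1), and let $L_n(g,v)$ be its empirical version. By conditional independence,

$$L(g_z,v)=0\quad\text{and}\quad L(g,v_z)=\mathrm E\,g(Y)-m(z)\qquad\text{for all }g\in\mathcal G_1,\ v\in\mathcal G_2 .$$

Let $\hat g$ minimize $\sup_{v\in\mathcal G_2}|L_n(g,v)|$ to within $1/n$. For measurability, choose it from the rescaled copies of a fixed countable dense subset of the unit ball of $\mathcal H_i$. Put $\hat m(z)=\mathrm E_n\,\hat g(Y)$ and

$$\Delta=\sup_{\mathcal G_1\times\mathcal G_2}|L_n-L|+\sup_{g\in\mathcal G_1}|(\mathrm E_n-\mathrm E)g(Y)| .$$

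Comparison with $g_z$ gives $|L(\hat g,v_z)|\le2\Delta+1/n$. Hence $|\hat m(z)-m(z)|\le3\Delta+1/n$.

By (2.2), $\Delta$ is at most $ch^{-\alpha_1-\alpha_2-1}$ times the largest norm among $O(h^{-2})$ centered averages of i.i.d. vectors in Hilbert spaces. Before centering, the summands have norm at most

$$\{1+|W-z|\rho_{\tau'+ih}(Z)^{1/2}\}\rho_{\tau+ih}(Y)^{1/2}+\rho_{\tau'+ih}(Z)^{1/2}$$

for some centers $\tau,\tau'$. By (D.1), their moments of order $l\ge2$ are at most $l!\,c^lh^{2-l}$.

The inequality of Pinelis and Sakhanenko (1986) states that, for centered i.i.d. vectors with $\mathrm E\|\xi\|^l\le\frac12l!\,\sigma^2b^{l-2}$ for all $l\ge2$,

$$P(\|\mathrm E_n\xi\|>t)\le2\exp\{-nt^2/(2\sigma^2+2bt)\}.$$

Apply it with $\sigma=c$ and $b=c/h$. A union bound and integration over $t$ give

$$\mathrm E\Delta^2\le c\,h^{-2\alpha_1-2\alpha_2-2}\,n^{-1}\log n .$$

If $\tau_1=\tau_2=x$, we use only the balls with $\tau=x$, and a variance calculation gives the same bound without the logarithm. Lemma 2.1 now yields both upper bounds, with $q=\lceil\beta\rceil$ and $h_n$ of order $(n/\log n)^{-\nu/(2\beta)}$ or $n^{-\nu/(2\beta)}$, respectively.

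For the lower bound, repeat the proof of Theorem 2.2(b) with $r=3$ and $\alpha=\max(\alpha_1,\alpha_2)$. Apply the same $U_\theta$ to three densities $k_0$, with exponents $\alpha$, $\alpha_1$ and $\alpha_2$ for $W$, $Y$ and $Z$. Steps 2 and 3 show that Condition D holds with $\tau_1=\tau_2=x$.

Every term in (5.10) contains remainders from two different measurements, whose exponents sum to at least $\alpha_1+\alpha_2$. So the bound (5.12) becomes $c\,\delta^{2\beta+2\alpha_1+2\alpha_2+2}$, and Step 5 gives the lower bound $cn^{-\nu}$. $\square$
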